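\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\tHam}{\widetilde{\mathit{Ham}}}
\newcommand{\tSymp}{\widetilde{\mathit{Symp}}}
\newcommand{\Cal}{\mathit{Cal}}
\newcommand{\cl}{\mathit{cl}}
\newcommand{\tphi}{\widetilde{\varphi}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

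\begin{document}

\title{Commutator length of Hamiltonian diffeomorphisms
of minimal symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a closed symplectic manifold $M$ the universal cover of the group
$\Ham(M)$ is known to have infinite commutator length. For $\Ham(M)$ itself
the question is harder, because the known quasimorphisms need not vanish on
Hamiltonian loops.

We prove that $\Ham(M)$ has infinite commutator length, and carries a non-zero
homogeneous quasimorphism, if the three-point genus zero Gromov--Witten
invariants of $M$ with positive Chern number vanish. This applies to every
closed K\"ahler manifold with nef canonical bundle. We obtain the same
conclusion for every minimal symplectic four-manifold. Here sphere bundles
over the torus require a different method. For them we construct new
Hofer-Lipschitz quasimorphisms as large-volume limits of invariants of
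Lagrangian links.
\end{abstract}

\tableofcontents

\section{An outline of the main results}

\subsection{Definitions and background}

The {\it commutator length} $\cl(x)$ of an element $x\in[G,G]$ is the least
number of commutators whose product is $x$. We write $\cl(G)$ for its supremum
over $[G,G]$ and put $\|x\|_{cl}=\lim_k \cl(x^k)/k$.

A function $f:G\to\R$ is a {\it quasimorphism} if its {\it defect}
$D=\sup|f(xy)-f(x)-f(y)|$ is finite. It is {\it homogeneous} if
$f(x^k)=kf(x)$ for all $k\in\Z$. Denote the space of homogeneous
quasimorphisms by $Q(G)$. We use the following standard facts \cite{Cal}.
\begin{itemize}
\item The {\it homogenization} $\lim_k f(x^k)/k$ of a quasimorphism $f$ lies
in $Q(G)$ and differs from $f$ by at most the defect of $f$.
\item Any $f\in Q(G)$ is invariant under conjugation and additive on commuting
elements. If it vanishes on a normal subgroup, it descends to the quotient.
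\item If $f\in Q(G)$ has defect $D$, then $|f(x)|\le 2D\,\cl(x)$ on $[G,G]$.
So $f(x)\ne0$ implies $\|x\|_{cl}>0$ and $\cl(G)=+\infty$.
\end{itemize}

Let $(M^{2n},\omega)$, $n\ge1$, be a closed connected symplectic manifold. A
Hamiltonian $H:[0,1]\times M\to\R$ generates a flow $\varphi^t_H$ by the rule
$\omega(X_t,\cdot)=-dH_t$, and hence an element $\tphi_H$ of the universal
cover $\tHam(M)$. The Hamiltonians form a group $\cH(M)$ with product and
inverse
\begin{equation}\label{eqn-sharp}
(H\sharp G)_t=H_t+G_t\circ(\varphi_H^t)^{-1},\qquad
\bar H_t=-H_t\circ\varphi_H^t .
\end{equation}
Let $\langle H\rangle$ be the mean value of $H$ on $[0,1]\times M$. Then
\[
H\mapsto [H]:=(\tphi_H,\langle H\rangle)
\]
is a homomorphism of $\cH(M)$ onto $\tHam(M)\times\R$. For a symplectic ball
$U\subset M$, let $\Ham_c(U)$ be the group generated by Hamiltonians with
compact support in $U$. We normalize its Calabi homomorphism by
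$\Cal(\varphi^1_H)=\langle H\rangle$.

By Banyaga's theorem \cite{Ban}, $\Ham(M)$ is perfect and is the commutator
subgroup of the identity component $\Symp_0(M)$ of the symplectomorphism
group. Entov \cite{Ent} proved that $\cl(\tHam(M))=+\infty$ for projective
spaces and Grassmannians, by means of the quantum Euler class, and also for
manifolds with $c_1=0$. The second result was extended by Py \cite{Py} to
monotone manifolds and by Shelukhin \cite{Sh} to all closed $M$. These
theorems concern the universal cover. Our subject is the group $\Ham(M)$
itself.

\begin{defin}
We call $(M,\omega)$ {\it GW-minimal} if its three-point genus zero
Gromov--Witten invariants vanish in every class $\beta$ with $c_1(\beta)>0$.
A symplectic four-manifold is {\it minimal} if it contains no symplectic
sphere of self-intersection $-1$.
\end{defin}

\subsection{The theorems}

\begin{thm}\label{thm-gw-minimal}
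Let $(M,\omega)$ be GW-minimal. Then there is a homogeneous quasimorphism on
$\Ham(M)$ which is non-zero on $\Ham_c(U)$ for every ball $U$. Hence every
ball supports a diffeomorphism $\varphi$ with $\|\varphi\|_{cl}>0$ in
$\Ham(M)$, and
\[
\cl(\Ham(M))=+\infty .
\]
\end{thm}

\begin{exam}\label{exam-minimal}
The following manifolds are GW-minimal.

\noindent 1) Closed K\"ahler manifolds with nef canonical bundle, that is,
all smooth minimal models. Indeed, they contain no rational curves with
$c_1>0$. The form $\omega$ may be any symplectic deformation of a K\"ahler
form.

\noindent 2) Manifolds on whose second homotopy group either $[\omega]=0$, or
$c_1=\kappa[\omega]$ with $\kappa\le0$.

\noindent 3) Minimal four-manifolds which are neither rational nor ruled, see
\cite[Remark 1.2]{McD-mon}.
\end{exam}

In dimension four we can also treat the remaining minimal manifolds.

\begin{thm}\label{thm-dim-four}
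Let $(M,\omega)$ be any minimal closed symplectic four-manifold. Then
$Q(\Ham(M))\ne0$, and so $\cl(\Ham(M))=+\infty$. If $M$ is rational or ruled,
then also $\cl(\Symp_0(M))=+\infty$.
\end{thm}

The main additional case is that of an $S^2$-bundle over $T^2$. Already for
$T^2\times S^2$ the quantum Euler class is zero, so the Floer-theoretic
estimate of \cite{Ent} does not apply. The fundamental group is abelian, so it
supplies no quasimorphisms either. The next theorem provides new ones.

\begin{thm}\label{thm-elliptic}
Let $M$ be an $S^2$-bundle over $T^2$ with any symplectic form, scaled so that
the fiber has area $1$. Put $b=\frac12\int_M\omega^2$.

\noindent 1) There is a Hofer-Lipschitz homogeneous quasimorphism on
$\tHam(M)$ which equals $-\Cal$ on all sufficiently small balls.

\noindent 2) If $b>1/2$, then $Q(\Ham(M))$ contains an infinite-dimensional
space of Hofer-Lipschitz quasimorphisms, all of which extend to $\Symp_0(M)$.
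\end{thm}

In particular, for each $g$ the Hofer distance to the set of products of $g$
commutators is unbounded on $\tHam(M)$. This distance is the function
$\Upsilon_{1,g}$ of \cite{Ent}.

The three theorems are proved in Section~\ref{subsec-proofs}, from two key
results established in Sections~\ref{sec-loops} and~\ref{sec-links}.

\begin{rem}
1) Quasimorphisms on $\Ham(M)$ itself were known for special families of
manifolds. These include surfaces \cite{GG}, projective spaces \cite{EP},
\cite{Ari}, the monotone $S^2\times S^2$ \cite{FOOO}, the blow-up of $T^4$ at
a point \cite{McD-mon}, and manifolds with suitable fundamental groups
\cite{Pol}.

\smallskip
\noindent 2) The work closest to Theorem~\ref{thm-gw-minimal} is that of
Lalonde, McDuff and Polterovich \cite{LMP} and of McDuff \cite{McD-fib},
\cite{McD-mon}. From them we take the idea of constraining a Hamiltonian loop
by the associativity of the quantum product on the associated fibration.
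McDuff used it to make asymptotic spectral invariants descend to $\Ham(M)$,
for instance when the quantum product is undeformed and $b_2>1$. Our argument
concerns a different invariant and allows arbitrary quantum corrections with
$c_1\le0$.

\smallskip
\noindent 3) Theorem~\ref{thm-elliptic} rests on the Floer theory of
Lagrangian links due to Mak and Smith \cite{MS}, Polterovich and Shelukhin
\cite{PS}, and Mak, Seyfaddini and Smith \cite{MSS1}, \cite{MSS2}. Cutting off
a Hamiltonian lifted to the universal cover is a device used by Lalonde and
McDuff \cite{LM-Hofer} in Hofer geometry.

\smallskip
\noindent 4) We do not settle whether $\cl(\Ham(M))=+\infty$ for every closed
$M$. In particular, non-minimal four-manifolds are not treated here.
\end{rem}

\section{From $\tHam(M)$ to $\Ham(M)$}

We first collect the known results that we need. The two key theorems are
stated in Section~\ref{subsec-key} and applied in Section~\ref{subsec-proofs}.

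\subsection{Hamiltonian loops and Shelukhin's quasimorphism}

A loop $\gamma\in\pi_1\Ham(M)$ defines, by clutching, a fibration
$P_\gamma\to S^2$ with fiber $M$. Let $c\in H^2(P_\gamma;\R)$ be the first
Chern class of the vertical tangent bundle. Let $u\in H^2(P_\gamma;\R)$ be the
{\it coupling class}, determined by the conditions $u|_M=[\omega]$ and
$u^{n+1}=0$. Following \cite{LMP}, set
\[
I(\gamma)=\int_{P_\gamma}c\,u^n .
\]

Let $\tau$ be the Barge--Ghys quasimorphism of a ball \cite{BG-Maslov}. It is
homogeneous and non-zero. Conjugation by a homothety of ratio $r<1$ multiplies
$\tau$ by $r^{2n}$ and $\Cal$ by $r^{2n+2}$. Thus $\tau$ and $\Cal$ are
linearly independent on $\Ham_c(U)$ for every ball $U$.

\begin{thm}[Shelukhin \cite{Sh}]\label{thm-shelukhin}
There is a quasimorphism $\fS\in Q(\tHam(M))$ with the following properties.
It is invariant under conjugation by symplectomorphisms. Its restriction to
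$\pi_1\Ham(M)$ is a constant multiple of $I$. On isotopies supported in a ball
it equals $\kappa_1\tau+\kappa_2\Cal$, where $\kappa_1\ne0$.
\end{thm}

\subsection{Ruled surfaces}\label{subsec-ruled}

Let $\Sigma$ be a closed surface of positive genus with an area form of total
area $b$, and let $S^2$ be the round sphere of area $1$. A homomorphism
$\pi_1\Sigma\to SO(3)$ defines the manifold
\begin{equation}\label{eqn-flat}
M=(\widetilde\Sigma\times S^2)/\pi_1\Sigma ,
\end{equation}
to which the product symplectic form descends. The trivial homomorphism gives
the trivial bundle. To get the non-trivial bundle, send the two generators of
one handle to the rotations by $\pi$ about two orthogonal axes, and the other
generators to the identity.

By Lalonde and McDuff \cite{LM-ruled}, cohomologous symplectic forms on an
$S^2$-bundle over a surface are diffeomorphic. Up to scale and the choice of
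orientations, the forms (\ref{eqn-flat}) represent all classes with non-zero
square. So it suffices to consider these {\it flat models}.

If $\Sigma=\R^2/\Gamma$, the translations of $\R^2$ induce a symplectic action
$v\mapsto T_v$ of $\R^2$ on $M$, and $T_v=Id$ for $v\in2\Gamma$. The cover of
$M$ given by the sublattice $2N\Gamma$ is the product $T^2\times S^2$ with
base area $4N^2b$.

\begin{prop}[McDuff \cite{McD-ruled}, see also \cite{Bu}]\label{prop-rank}
For the product $T^2\times S^2$ with sufficiently large base area,
$\pi_1\Symp_0$ has rank $3$.
\end{prop}

The loops of translations have fluxes spanning $H^1(T^2\times S^2;\R)=\R^2$,
and $\pi_1\Ham$ lies in the kernel of the flux. Hence in this situation
$\pi_1\Ham$ has rank at most $1$.

\subsection{The key theorems}\label{subsec-key}

\begin{thm}\label{thm-I}
If $(M,\omega)$ is GW-minimal, then $I(\gamma)=0$ for all
$\gamma\in\pi_1\Ham(M)$.
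\end{thm}

The proof is given in Section~\ref{sec-loops}. For the second result, call a
pair of rational numbers $(B,C)$ {\it admissible} if $C>0$ and $B>C+1/2$.

\begin{thm}\label{thm-m}
Let $M$ be a flat model over $T^2=\R^2/\Gamma$, with base area $b$. For each
admissible pair there is a homogeneous quasimorphism $\fm=\fm^M_{B,C}$ on
$\tHam(M)\times\R$ with the following properties.

\smallskip
\noindent 1) For all $H,G\in\cH(M)$,
\[
\int_0^1\min_M(H_t-G_t)\,dt\le\fm[H]-\fm[G]\le\int_0^1\max_M(H_t-G_t)\,dt .
\]

\noindent 2) Let $\Delta\subset T^2$ be a symplectically embedded closed round
disc with coordinate $z$. Let $H$ be the pull-back to $M$ of a function
$h(\pi|z|^2)$ supported in the interior of $\Delta$. Then
\[
\fm[H]=\frac Cb\sum_{j\ge0}h(B+jC).
\]

\noindent 3) $\fm[H\circ T_v]=\fm[H]$ for all $v\in\R^2$.

\smallskip
\noindent 4) If $p:M'\to M$ is the cover given by a sublattice of finite
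index, then $\fm^{M'}_{B,C}[H\circ p]=\fm^M_{B,C}[H]$.
\end{thm}

The proof occupies Section~\ref{sec-links}. We use the same letter $\fm$ for
the restriction to $\tHam(M)\times\{0\}$. By part 1,
\[
\fm(\tphi_H)=\fm[H]-\langle H\rangle ,
\]
and this restriction is Hofer-Lipschitz. Suppose that $H$ is supported over
the interior of a disc of area less than $B$. Then $|H|$ is bounded by a
function as in part 2 with $h=0$ on $[B,+\infty)$. So $\fm[H]=0$ by parts 1
and 2. Therefore
\begin{equation}\label{eqn-calabi}
\fm=-\Cal\quad\hbox{on all sufficiently small balls.}
\end{equation}

\subsection{Proofs of Theorems~\ref{thm-gw-minimal}, \ref{thm-dim-four}
and~\ref{thm-elliptic}}\label{subsec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-gw-minimal}]
By Theorems~\ref{thm-shelukhin} and~\ref{thm-I}, $\fS$ vanishes on
$\pi_1\Ham(M)$, so it descends to $\Ham(M)$. Its restriction
$\kappa_1\tau+\kappa_2\Cal$ to $\Ham_c(U)$ is non-zero.
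\end{proof}

The other two theorems need three lemmas on ruled surfaces. In the first two,
$M$ is a flat model over the torus. Choose a finite cover $p:M'\to M$ to which
Proposition~\ref{prop-rank} applies. Lifting of isotopies is a homomorphism
$\tHam(M)\to\tHam(M')$. Denote by $\fS'$ the pull-back under it of Shelukhin's
quasimorphism of $M'$.

\begin{lem}\label{lem-descent}
Let $V\subset Q(\tHam(M))$ be spanned by $\fS'$ and all the $\fm^M_{B,C}$. The
elements of $V$ which descend to $\Ham(M)$ form a subspace $V_0$ of
codimension at most one.
\end{lem}

\begin{proof}
By part 4 of Theorem~\ref{thm-m}, $V$ is the pull-back of a subspace
$V'\subset Q(\tHam(M'))$. A homogeneous quasimorphism restricts to a
homomorphism on the abelian group $\pi_1\Ham(M')$, whose rank is at most one.
So the elements of $V'$ vanishing on this group form a subspace of codimension
at most one.

A loop in $\Ham(M)$ lifts to a path in $\Ham(M')$ which ends at a deck
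transformation. Hence some power of it lifts to a loop. By homogeneity, the
pull-backs of the above elements vanish on $\pi_1\Ham(M)$.
\end{proof}

\begin{lem}\label{lem-extension}
Every $f\in V_0$ extends to an element of $Q(\Symp_0(M))$.
\end{lem}

\begin{proof}
The kernel of the flux homomorphism $\tSymp_0(M)\to H^1(M;\R)=\R^2$ is
$\tHam(M)$ \cite{Ban}. The translations split this homomorphism, so
$\tSymp_0(M)=\tHam(M)\rtimes\R^2$.

By Theorem~\ref{thm-shelukhin} and part 3 of Theorem~\ref{thm-m}, $f$ is
invariant under $\R^2$. Hence $(\tphi,v)\mapsto f(\tphi)$ is a quasimorphism
on the semidirect product. Its homogenization extends $f$, and vanishes on
$\R^2$ and on $\pi_1\Ham(M)$.

The flux group is discrete \cite{Ono}, and the fluxes of the loops of
translations form a lattice in $H^1(M;\R)$. So these loops, together with
$\pi_1\Ham(M)$, generate a subgroup of finite index in $\pi_1\Symp_0(M)$. The
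extension therefore vanishes on $\pi_1\Symp_0(M)$ and descends.
\end{proof}

The last lemma is an instance of a construction of Polterovich \cite{Pol},
applied to the quasimorphisms of \cite{BG-surf}. We include the short proof.

\begin{lem}\label{lem-hyperbolic}
If $M$ is a flat model over a surface $\Sigma$ of genus at least two, then
some element of $Q(\Symp_0(M))$ is non-zero on $\Ham(M)$.
\end{lem}

\begin{proof}
Fix a hyperbolic metric on $\Sigma$, a separating simple closed geodesic
$\ell$, and a $1$-form $\alpha$ with $\int_\ell\alpha\ne0$. Since
$\pi_1\Sigma$ has trivial center, lifting isotopies defines an action of
$\Symp_0(M)$ on $\widetilde\Sigma\times S^2$ which commutes with the deck
group.

Let $f(\varphi,x)$ be the integral of $\alpha$ over the geodesic segment
between the projections of $x$ and $\varphi(x)$ to $\widetilde\Sigma$. As a
function of $x$ it descends to $M$. Geodesic triangles have area less than
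$\pi$, so $f(\varphi)=\int_Mf(\varphi,x)\,\omega^2$ is a quasimorphism by
Stokes' theorem.

Take area coordinates $(q,p)\in\R/\Z\times(-\epsilon,\epsilon)$ near $\ell$.
Let $H$ be the pull-back to $M$ of a function equal to $h(p)$ on this annulus,
and to $0$ and $1$ on the two components of its complement. In time $k$ a
point at level $p$ makes $\pm kh'(p)$ turns along $\ell$. Thus
$f(\varphi_H^k,x)=\pm kh'(p)\int_\ell\alpha+O(1)$ over the annulus, and
$f(\varphi_H^k,x)=0$ elsewhere. As $\int h'\,dp=1$, the homogenization of $f$
is non-zero at $\varphi^1_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dim-four}]
If $M$ is neither rational nor ruled, apply Theorem~\ref{thm-gw-minimal} and
Example~\ref{exam-minimal}. Otherwise $M$ is, up to scale, the standard
$\C P^2$, a product of two spheres, or a flat model \cite{LM-ruled},
\cite{McS}. In the first two cases $\Symp_0(M)=\Ham(M)$.

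For $\C P^2$ the group $\pi_1\Ham$ is finite \cite{Gr}, so $\fS$ descends.

For a product of two spheres $\pi_1\Ham$ has rank at most one \cite{AM}.
Moreover, $\tHam$ has a homogeneous quasimorphism equal to $\Cal$ on small
balls \cite{EP}, \cite{Os}. It is linearly independent of $\fS$, so a non-zero
combination of the two descends.

Flat models of genus at least two are covered by Lemma~\ref{lem-hyperbolic}.

Finally, let $M$ be a flat model over the torus. The lift to $M'$ of an
isotopy supported in a ball is a product of $\deg p$ commuting copies of it.
So on a ball $\fS'$ is a combination of $\tau$ and $\Cal$ in which $\tau$ has
a non-zero coefficient. By (\ref{eqn-calabi}), $\fS'$ and $\fm$ are linearly
independent. Hence $\dim V\ge2$, and $V_0\ne0$ by Lemma~\ref{lem-descent}.
Lemma~\ref{lem-extension} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-elliptic}]
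Part 1 is (\ref{eqn-calabi}). For part 2, choose admissible pairs $(B_i,C_i)$,
$i\ge1$, with distinct $B_i\in(1/2,b)$. A round disc of any area less than $b$
embeds symplectically in the base. So for every $h\in C^\infty_c((0,b))$ there
is a Hamiltonian $H$ with
\[
\fm_{B_i,C_i}(\tphi_H)
=\frac1b\Big(C_i\sum_{j\ge0}h(B_i+jC_i)-\int_0^bh\Big)\quad\hbox{for all }i.
\]
Regard the right-hand sides as signed measures on $(0,b)$. A non-trivial
linear combination of them has an atom at the smallest $B_i$ that occurs.
Hence the $\fm_{B_i,C_i}$ are linearly independent. By
Lemma~\ref{lem-descent} their span meets $V_0$ in an infinite-dimensional
space, to which Lemma~\ref{lem-extension} applies.
\end{proof}

\section{Quantum cohomology of $P_\gamma$ and the proof of
Theorem~\ref{thm-I}}\label{sec-loops}

Fix a loop $\gamma$ and write $P=P_\gamma$. We will express the intersection
numbers of $u$ and $c$ on $P$ through logarithmic derivatives of the Seidel
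element of $\gamma$.

\subsection{Fiber classes, section classes and the Seidel element}

Let $\mathbb K$ be the field of series $\sum r_it^{\epsilon_i}$ with
$r_i,\epsilon_i\in\R$ and $\epsilon_i\to+\infty$, and put
$\Lambda=\mathbb K[q,q^{-1}]$. Write $H(M)$ and $H(P)$ for the even cohomology
with coefficients in $\Lambda$. In the quantum product $*$ on $H(M)$ a class
$\beta$ has weight $q^{c_1(\beta)}t^{\omega(\beta)}$.

Let $r:H(P)\to H(M)$ be the restriction to a fiber and $\iota:H(M)\to H(P)$
the push-forward. Then $\int_Px\,\iota(a)=\int_Mr(x)\,a$, and
$\ker r=\mathrm{im}\,\iota$ by the Wang sequence. Put $F=\iota(1)$, so that
$r(F)=0$.

The manifold $P$ has a symplectic form in the class $u+KF$ for large $K$. It
tames an almost complex structure for which $P\to S^2$ is holomorphic. Hence
the Gromov--Witten invariants of $P$ vanish in the classes $A$ with $F(A)<0$.
For $d\ge0$ define a $\Lambda$-bilinear operation $\star_d$ on $H(P)$ by
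\[
\int_P(x\star_dy)\,z=\sum_{F(A)=d}\langle x,y,z\rangle^P_A\;
q^{c(A)}t^{u(A)} .
\]
We abbreviate $\star_0$ to $\circ$ and $\star_1$ to $\bullet$. The product
$\circ$ has unit $1$. For ordinary cohomology classes, $x\circ y$ is the cup
product plus terms with positive powers of $t$. The part of degree one over
$S^2$ in the associativity law of $P$ reads
\begin{equation}\label{eqn-assoc}
(x\circ y)\bullet z+(x\bullet y)\circ z
=x\bullet(y\circ z)+x\circ(y\bullet z).
\end{equation}
Define a $\Lambda$-linear map $s:H(M)\to H(P)$ by $s(a)=F\bullet\iota(a)$.

Besides the usual axioms of Gromov--Witten theory we need two standard facts.
They hold for all closed $M$ by \cite{LMP} and \cite{McD-fib}; see also
\cite{Sei} and \cite[Chapter 11]{McS}.

\begin{prop}\label{prop-seidel}
1) $\iota(a)\circ y=\iota(a*r(y))$ for all $a\in H(M)$ and $y\in H(P)$.

\noindent 2) There is an invertible element $S\in(H(M),*)$, the Seidel
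element, such that $r(s(a))=S*a$ for all $a\in H(M)$.
\end{prop}

Part 1 says that a fiber class invariant of $P$ with one constraint inside a
fiber is an invariant of $M$. Part 2 says that for ordinary classes $a,a'$
\begin{equation}\label{eqn-seidel}
\int_M(S*a)\,a'=\sum_{F(\sigma)=1}
\langle\iota a,\iota a'\rangle^P_\sigma\;q^{c(\sigma)}t^{u(\sigma)} .
\end{equation}

Let $\cS$ be the matrix of the map $a\mapsto S*a$ in a homogeneous basis of
the real even cohomology of $M$. The derivations
\[
\partial_u=t\,\frac{\partial}{\partial t},\qquad
\partial_c=q\,\frac{\partial}{\partial q}
\]
of $\Lambda$ act on $\cS$ entry by entry.

\begin{lem}\label{lem-recursion}
For $y\in\{u,c\}$ and $a\in H(M)$,
\[
s(a)\circ y=s(a*r(y))+\iota\big((\partial_y\cS)\,a\big).
\]
\end{lem}

\begin{proof}
Both sides are $\Lambda$-linear in $a$, so let $a$ be an ordinary class. By
part 1 of Proposition~\ref{prop-seidel}, $F\circ\iota(a)=0$ and
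$F\circ x=\iota(r(x))$ for all $x$. Thus (\ref{eqn-assoc}), applied to $F$,
$\iota(a)$ and $y$, becomes
\[
s(a)\circ y=s(a*r(y))+\iota\,r\big(\iota(a)\bullet y\big).
\]
For an ordinary class $a'$ the divisor axiom gives
\[
\int_Mr\big(\iota(a)\bullet y\big)\,a'
=\sum_{F(\sigma)=1}y(\sigma)\,\langle\iota a,\iota a'\rangle^P_\sigma\;
q^{c(\sigma)}t^{u(\sigma)} .
\]
This is the derivative $\partial_y$ of (\ref{eqn-seidel}). Hence
$r(\iota(a)\bullet y)=(\partial_y\cS)\,a$.
\end{proof}

\subsection{The filtration by degree}

From now on $M$ is GW-minimal. Let $\cF^j\subset H(M)$ be spanned over
$\Lambda$ by the ordinary classes of degree at least $2j$. A class $\beta$
contributes to $a*a'$ in degree $\deg a+\deg a'-2c_1(\beta)$. Therefore
\[
\cF^i*\cF^j\subset\cF^{i+j},\qquad\cF^{n+1}=0 .
\]
This is the only place where the hypothesis is used.

Write $S=\lambda\cdot1+S'$ with $\lambda\in\Lambda$ and $S'\in\cF^1$. Since
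$S$ is invertible and $\cF^1$ is a proper ideal, $\lambda\ne0$. By the
dimension formula, the term of $\sigma$ in (\ref{eqn-seidel}) vanishes unless
$\deg a+\deg a'=2n+2c(\sigma)$. Taking $a=1$ and $\deg a'=2n$, we see that
only classes with $c(\sigma)=0$ contribute to $\lambda$. So
$\lambda\in\mathbb K$. If $t^\nu$ is the lowest power of $t$ in $\lambda$,
then
\begin{equation}\label{eqn-log}
\partial_c\lambda=0,\qquad
\frac{\partial_u\lambda}{\lambda}=\nu+(\hbox{positive powers of }t).
\end{equation}

\begin{lem}\label{lem-trace}
Let $y_0,\dots,y_n\in\{u,c\}$ and put $\bar y_j=r(y_j)$. Then
\[
\int_Py_0\circ\dots\circ y_n=\sum_{j=0}^n
\frac{\partial_{y_j}\lambda}{\lambda}
\int_M\bar y_0*\dots*\bar y_{j-1}*\bar y_{j+1}*\dots*\bar y_n .
\]
\end{lem}

\begin{proof}
Put $a_0=S^{-1}$ and $a_{j+1}=a_j*\bar y_j$, so that $a_j\in\cF^j$. Repeated
use of Lemma~\ref{lem-recursion} and of part 1 of
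Proposition~\ref{prop-seidel} gives
\begin{equation}\label{eqn-iterated}
s(a_0)\circ y_0\circ\dots\circ y_n=s(a_{n+1})+\sum_{j=0}^n
\iota\Big(\big((\partial_{y_j}\cS)a_j\big)*\bar y_{j+1}*\dots*\bar y_n\Big).
\end{equation}

Consider the left-hand side. Since $r(s(a_0))=1$, we have $s(a_0)=1+\iota(e)$
for some $e\in H(M)$. The term $\iota(e)$ contributes
$\iota(e*\bar y_0*\dots*\bar y_n)$, which vanishes because $\cF^{n+1}=0$. So
the left-hand side equals $y_0\circ\dots\circ y_n$.

On the right-hand side, $a_{n+1}=0$ for the same reason. The matrix
$\cS-\lambda\,Id$ maps each $\cF^j$ to $\cF^{j+1}$, and hence so do its
derivatives. Also $a_0\equiv\lambda^{-1}$ modulo $\cF^1$. Therefore
\[
(\partial_{y_j}\cS)\,a_j\equiv\frac{\partial_{y_j}\lambda}{\lambda}\;
\bar y_0*\dots*\bar y_{j-1}\pmod{\cF^{j+1}} .
\]
The error term is killed by the remaining $n-j$ factors in
(\ref{eqn-iterated}). Integration over $P$ finishes the proof.
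\end{proof}

\subsection{Proof of Theorem~\ref{thm-I}}

We compare the coefficients of $t^0$ on the two sides of
Lemma~\ref{lem-trace}, using (\ref{eqn-log}). For $y_0=\dots=y_n=u$ this gives
\[
0=\int_Pu^{n+1}=(n+1)\,\nu\int_M\omega^n ,
\]
so $\nu=0$. For $y_0=c$ and $y_1=\dots=y_n=u$ it gives
\[
I(\gamma)=\int_Pc\,u^n=n\,\nu\int_Mc_1\,\omega^{n-1}=0 .
\]
This proves the theorem.\qed

\section{Lagrangian links and the proof of
Theorem~\ref{thm-m}}\label{sec-links}

Fix an admissible pair $(B,C)$. We lift a Hamiltonian from $M$ to
$\R^2\times S^2$, cut it off over a large disc, and close that disc up to a
sphere. We then evaluate the quasimorphism of a link whose number of
components is proportional to the area of the disc. The defect stays bounded
as the disc grows, and the effect of the cut-off disappears.

\subsection{The quasimorphisms $\mu_k$ on a product of spheres}

For $k\ge2$ put $A_k=2B+(k-1)C$ and $N_k=S^2(A_k)\times S^2$, where the two
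factors have areas $A_k$ and $1$. Let $\D(R)\subset\R^2$ be the open disc of
radius $R$ about the origin, and define $R_k$ by $\pi R_k^2=A_k$. Identify
$\D(R_k)$ symplectically with the complement of a pole in $S^2(A_k)$. Consider
the Lagrangian tori
\[
L_j=\{\pi|z|^2=B+jC\}\times\{\hbox{equator}\}\subset N_k,\qquad 0\le j<k .
\]

\begin{thm}[\cite{PS}, \cite{MSS2}]\label{thm-links}
There are homogeneous quasimorphisms $\mu_k$ on $\tHam(N_k)\times\R$ with the
following properties.

\noindent 1) If $H\le G$, then $\mu_k[H]\le\mu_k[G]$.

\noindent 2) If $H$ is time-independent and equals a constant $h_j$ on each
$L_j$, then $\mu_k[H]=\frac1k\sum_jh_j$.

\noindent 3) The defects of the $\mu_k$ are bounded by a constant $D$
independent of $k$.
\end{thm}

We explain how this statement is read off from the references. The function
$\mu_k$ is the group estimator of \cite[Section 2]{PS}, with the symplectic
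form multiplied by $A_k$. Admissibility is the condition $0<a<B-C$ of that
paper for $a=1/2$. Parts 1 and 2 are the monotonicity and the Lagrangian
control proved there.

Equivalently, $k\mu_k$ is the homogenized spectral invariant of the torus
$L_0\times\dots\times L_{k-1}$ in the $k$-th symmetric product of $N_k$. By
\cite[Proposition 2.10]{MSS2} and the discussion following it, this invariant
is a quasimorphism. Before homogenization, the defect of the corresponding
Hamiltonian spectral invariant is at most $\mathrm{val}(Z_k)$. Here $Z_k$ is
the Hessian determinant of the disc potential at the critical point used.

The potential is computed in \cite{MS} and \cite{PS}. Let $p_1,\dots,p_k$ be
the holonomy variables of the circles in $S^2(A_k)$, and $q_1,\dots,q_k$ those
of the equators. The term of lowest order is $T^{1/2}\sum_i(q_i+q_i^{-1})$.
The variables $p_i$ first appear in order $T^B$. At the critical values of the
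$q_i$ they appear there through a combination of
\[
p_1^{-1},\quad p_1/p_2,\quad\dots,\quad p_{k-1}/p_k,\quad p_k
\]
with non-zero coefficients. Both leading terms have only non-degenerate
critical points. So the Hessian has two diagonal $k\times k$ blocks of orders
$T^{1/2}$ and $T^B$, each with invertible leading term. Its mixed entries have
order at least $T^B$. Since $B>1/2$, we get $\mathrm{val}(Z_k)=k(B+1/2)$.
Division by $k$ gives part 3.

\subsection{Truncations}

For $\rho>0$ put $W_k(\rho)=\D(R_k-\rho)\times S^2$. This is a subset both of
$N_k$ and of the universal cover $\R^2\times S^2$ of $M$. Denote by
$\widetilde H$ the lift of $H\in\cH(M)$ to the cover.

\begin{defin}
A {\it truncation} of $H\in\cH(M)$ is a uniformly bounded sequence of
Hamiltonians $H_k\in\cH(N_k)$ such that, for some $\rho$ and all large $k$,
one has $H_k=\widetilde H$ on $[0,1]\times W_k(\rho)$.
\end{defin}

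Choose smooth functions $\chi_k:\R^2\to[0,1]$ which are equal to $1$ on
$\D(R_k-1)$ and have compact support in $\D(R_k)$. Then $\chi_k\widetilde H$
is a truncation of $H$.

\begin{lem}\label{lem-truncation}
1) If $K_k$ is a truncation of the zero Hamiltonian, then $\mu_k[K_k]\to0$.

\noindent 2) If $H_k$ and $G_k$ are truncations of $H$ and $G$, then
$H_k\sharp G_k$ and $\bar H_k$ are truncations of $H\sharp G$ and $\bar H$.
\end{lem}

\begin{proof}
1) Suppose that $|K_k|\le E$, and that $K_k=0$ on $W_k(\rho)$. The annulus
$\D(R_k)\setminus\D(R_k-\rho)$ has area at most $2\pi\rho R_k$. So at most
$1+2\pi\rho R_k/C=O(\sqrt k)$ of the tori $L_j$ lie outside $W_k(\rho)$.
Choose a function $E_k\ge0$ on $N_k$ which equals $E$ outside $W_k(\rho)$ and
vanishes on the tori inside $W_k(\rho)$. Then $-E_k\le K_k\le E_k$. By parts 1
and 2 of Theorem~\ref{thm-links}, $|\mu_k[K_k]|=O(1/\sqrt k)$.

2) Since $M$ is compact, the $\R^2$-component of the Hamiltonian vector field
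of $\widetilde H$ has length at most some constant $v$. Suppose that
$H_k=\widetilde H$ on $W_k(\rho)$. Then on $W_k(\rho+v)$ the maps
$(\varphi^t_{H_k})^{\pm1}$ agree with $(\varphi^t_{\widetilde H})^{\pm1}$, and
they change the $\R^2$-coordinate by at most $v$. The claim now follows from
(\ref{eqn-sharp}).
\end{proof}

Fix a non-principal ultrafilter $\cU$ on the positive integers and define
\[
m(H)=\lim_{\cU}\mu_k[\chi_k\widetilde H].
\]
The limit is finite because $|\mu_k[\chi_k\widetilde H]|\le\max|H|$.

\subsection{$m$ is a quasimorphism}

Let $H_k$ be any truncation of $H$. By part 2 of Lemma~\ref{lem-truncation},
$\bar H_k\sharp(\chi_k\widetilde H)$ is a truncation of zero. Part 1 of that
lemma and the bound on the defect of $\mu_k$ then give
\begin{equation}\label{eqn-any}
\big|\,m(H)-\lim_{\cU}\mu_k[H_k]\,\big|\le D .
\end{equation}
Apply this to the truncation
$(\chi_k\widetilde H)\sharp(\chi_k\widetilde G)$ of $H\sharp G$. We obtain
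\[
|m(H\sharp G)-m(H)-m(G)|\le2D .
\]
Let $\fm\in Q(\cH(M))$ be the homogenization of $m$. Then $|\fm-m|\le2D$.

\subsection{$\fm$ descends to $\tHam(M)\times\R$}

It is enough to show that $m$ vanishes on the kernel of $H\mapsto[H]$. Let $H$
lie in this kernel. Then there is a smooth family $H^s$, $0\le s\le1$, with
\[
H^0=0,\qquad H^1=H,\qquad\varphi^1_{H^s}=Id,\qquad\langle H^s\rangle=0 .
\]

Recall the variation formula for a family of Hamiltonians $G^s$ on a closed
symplectic manifold, with $G^0=0$. The path $s\mapsto\varphi^1_{G^s}$ is
generated by the Hamiltonian $K$ defined by
\begin{equation}\label{eqn-variation}
K\big(s,\varphi^1_{G^s}(x)\big)
=\int_0^1\frac{\partial G^s}{\partial s}\big(t,\varphi^t_{G^s}(x)\big)\,dt .
\end{equation}
This path is homotopic with fixed ends to the flow of $G^1$. Moreover
(\ref{eqn-variation}) gives $\langle K\rangle=\langle G^1\rangle$. Thus
$[K]=[G^1]$.

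Take first $G^s=H^s$ on $M$. The path is then constant, so each function
$K(s,\cdot)$ is constant. Its mean is $\frac{d}{ds}\langle H^s\rangle=0$.
Hence the integral in (\ref{eqn-variation}) vanishes identically.

Now take $G^s=\chi_k\widetilde H^s$ on $N_k$, and let $K_k$ be given by
(\ref{eqn-variation}). The functions $K_k$ are uniformly bounded. As in
Lemma~\ref{lem-truncation}, there is a number $\rho$, independent of $k$ and
$s$, such that the trajectories ending in $W_k(\rho)$ stay in $W_k(1)$. Along
them the integral equals the corresponding integral on $M$, which is zero. So
$K_k$ is a truncation of zero, and
\[
\mu_k[\chi_k\widetilde H]=\mu_k[K_k]\to0 .
\]
Hence $m(H)=0$.

\subsection{The four properties of $\fm$}

\noindent{\bf Part 1.} If $H\le G$, then $m(H)\le m(G)$ because $\chi_k\ge0$.
Reparametrize time in the same way for $H$ and $G$, so that both vanish near
$t=0$ and $t=1$, and concatenate $l$ copies. This gives Hamiltonians
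$H^{(l)}\le G^{(l)}$ representing $[H]^l$ and $[G]^l$. Therefore
$l\,\fm[H]\le l\,\fm[G]+4D$ for all $l$, and so $\fm[H]\le\fm[G]$.

A constant $\theta$ is a truncation of itself, and $\mu_k[\theta]=\theta$. By
(\ref{eqn-any}) and homogeneity, $\fm(Id,\theta)=\theta$. The element
$(Id,\theta)$ is central. Hence for any function $\theta(t)$ of time alone
\[
\fm[H+\theta]=\fm[H]+\int_0^1\theta(t)\,dt .
\]
Together with monotonicity this proves part 1.

\medskip
\noindent{\bf Part 2.} The preimage of $\Delta$ in $\R^2$ is a $\Gamma$-orbit
of disjoint closed discs. The number $n_k$ of those contained in $\D(R_k)$ is
$A_k/b+O(R_k)$, so $n_k/k\to C/b$. Let $H_k$ be equal to $\widetilde H$ over
these discs and to zero elsewhere. This is a truncation of $H$.

The function $H_k$ is a sum of $n_k$ functions with disjoint supports, and
$\mu_k$ is additive on commuting elements. Any two symplectic embeddings of a
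closed disc into a sphere are Hamiltonian isotopic. So each summand is
conjugate to the function $h(\pi|z|^2)$ centered at the origin of $\D(R_k)$.
By part 2 of Theorem~\ref{thm-links},
\[
\mu_k[H_k]=\frac{n_k}{k}\sum_{j=0}^{k-1}h(B+jC)\ \longrightarrow\
\frac Cb\sum_{j\ge0}h(B+jC).
\]
By (\ref{eqn-any}) this limit differs from $\fm[H]$ by at most $3D$. Replacing
$h$ by $lh$ and letting $l\to\infty$ removes the error.

\medskip
\noindent{\bf Part 3.} Cutting off a linear Hamiltonian by $\chi_k$ gives a
Hamiltonian diffeomorphism $\psi_k$ of $N_k$ which is the translation by $v$
on $W_k(|v|+1)$. Then $(\chi_k\widetilde H)\circ\psi_k$ is a truncation of
$H\circ T_v$. Since $\mu_k$ is invariant under conjugation, (\ref{eqn-any})
gives $|m(H\circ T_v)-m(H)|\le D$. The map $H\mapsto H\circ T_v$ is an
automorphism of $\cH(M)$, so homogenization yields $\fm[H\circ T_v]=\fm[H]$.

\medskip
\noindent{\bf Part 4.} Use the same $\chi_k$ and $\cU$ for $M$ and $M'$. The
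Hamiltonians $H$ and $H\circ p$ have the same lift to $\R^2\times S^2$, and
$H\mapsto H\circ p$ is a homomorphism. So the values of $m$ agree, and
therefore so do those of $\fm$.

\medskip
This completes the proof of Theorem~\ref{thm-m}.\qed

\end{document}
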